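\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\real}{{\rm Re}\,}
\newcommand{\dive}{{\rm div}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Stability of multivalued harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A harmonic function which branches along a submanifold of codimension 2 usually does so like $\real z^{1/2}$. The functions needed in gauge theory and calibrated geometry branch like $\real z^{3/2}$, and this is a condition on the submanifold. Donaldson \cite{D} proved that, under a nondegeneracy hypothesis, a submanifold satisfying the condition can be adjusted to follow a $C^{\infty}$-small change of the Riemannian metric. In this paper we show that the change need only be small in $C^{0}$. We also find the exact regularity of the submanifold for each H\"older class of metrics, and we prove that the nondegeneracy hypothesis is necessary.

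We recall the setting of \cite{D}. Let $M$ be a closed connected manifold of dimension $n\geq 2$ and $\Sigma\subset M$ a nonempty closed co-oriented submanifold of codimension 2. Let $E$ be a flat Euclidean line bundle over $M\setminus\Sigma$ with holonomy $-1$ around the meridians of $\Sigma$. A nonzero class $h$ in $H^{1}=H^{1}(M\setminus\Sigma;E)$ defines a flat affine bundle $E_{+}$ modelled on $E$, which is canonically identified with $E$ near $\Sigma$. For each metric $g$ there is one harmonic section $\phi$ of $E_{+}$ with finite energy. Suppose that $g$ and $\Sigma$ are smooth. Write $N$ for the normal bundle, $\zeta$ for the complex normal coordinate and $r=|\zeta|$. Then
$$\phi=\real(\bA\zeta^{1/2})+O(r^{3/2})$$
for a section $\bA$ of $N^{-1/2}$, and if $\bA=0$ then
$$\phi=\real(\bB\zeta^{3/2})+O(r^{2})$$
for a section $\bB$ of $N^{-3/2}$. We call $\Sigma$ a {\it solution} for $(g,h)$ if $\bA=0$, and a {\it nondegenerate} solution if in addition $\bB$ has no zeros.

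These notions make sense when $g$ is only continuous and $\Sigma$ is only $C^{1}$. In that case a solution is a submanifold for which $|\phi|\leq C\,\dist(\cdot,\Sigma)$ near $\Sigma$. It is nondegenerate if at each $x\in\Sigma$ we have $\phi(y)=\real(b\zeta^{3/2})+o(|y-x|^{3/2})$ with $b\neq0$, where $\zeta$ is a linear complex coordinate on the normal plane at $x$.

Fix a smooth solution $\Sigma_{0}$ for smooth data $(g_{0},h_{0})$, and measure distances with $g_{0}$. For small $\delta>0$ let $\cV_{\delta}$ be the set of closed $C^{1}$ submanifolds $\Sigma$ with the following properties.
\begin{description}
\item[(V1)] The Hausdorff distance between $\Sigma$ and $\Sigma_{0}$ is less than $\delta^{3}$.
\item[(V2)] For $x\in\Sigma$ and $\rho\leq\delta^{2}$ there is an $(n-2)$-plane $\Pi$ through $x$, in normal coordinates at $x$, such that $\Sigma\cap B(x,\rho)$ lies within $\delta\rho$ of $\Pi$ and $\Pi\cap B(x,\rho)$ lies within $\delta\rho$ of $\Sigma$.
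\item[(V3)] $\Sigma$ is the image of $\Sigma_{0}$ under an ambient $C^{1}$ isotopy supported in the $\delta$-neighbourhood of $\Sigma_{0}$.
\end{description}
This set contains a $C^{1}$ neighbourhood of $\Sigma_{0}$. We use (V3) to transport $E$ and $H^{1}$ to $M\setminus\Sigma$.

\begin{thm}
Suppose that $\Sigma_{0}$ is nondegenerate. For each sufficiently small $\delta>0$ there is an $\eps>0$ with the following property. Let $s>0$ be any non-integer, let $g$ be a metric of class $C^{s}$, and suppose that
$$\sup_{M}|g-g_{0}|+|h-h_{0}|<\eps.$$
Then $\cV_{\delta}$ contains exactly one solution $\Sigma(g,h)$ for $(g,h)$. This solution is nondegenerate and of class $C^{s+1}$. The map $(g,h)\mapsto\Sigma(g,h)$ is continuous from $C^{s}$ to $C^{s'+1}$ for $0<s'<s$.
\end{thm}

The number $\eps$ depends neither on $s$ nor on the $C^{s}$ norm of $g$. In particular every smooth metric in a fixed $C^{0}$ neighbourhood of $g_{0}$ has a smooth nondegenerate solution. Our second result is a converse.

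\begin{thm}
Suppose that $\bB$ vanishes at some point of $\Sigma_{0}$. Then there is a smooth family of smooth metrics $g_{c}$, for $c$ near $0$ in $\bC$, equal to $g_{0}$ for $c=0$ and equal to $g_{0}$ near $\Sigma_{0}$ for all $c$, with the following property. On no neighbourhood of $0$ is there a family $\Sigma_{c}$ of solutions for $(g_{c},h_{0})$ which passes through $\Sigma_{0}$ at $c=0$ and is continuous in the $C^{\infty}$ topology.
\end{thm}

Nothing is assumed here about the zero set of $\bB$ or its order of vanishing. Together the two theorems characterise the stable solutions.

\begin{cor}
For a smooth solution $\Sigma_{0}$ the following are equivalent.
\begin{enumerate}
\item $\bB$ has no zeros.
\item $\Sigma_{0}$ extends to a family of solutions $\Sigma(g)$ for $(g,h_{0})$, defined and continuous near $g_{0}$ in the $C^{\infty}$ topologies.
\item The conclusion of Theorem 1 holds.
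\end{enumerate}
\end{cor}

Five comments will place these results in context.

\begin{enumerate}
\item Donaldson's theorem \cite[Theorem 1]{D} gives existence and uniqueness in $C^{\infty}$ neighbourhoods of $g_{0}$ and $\Sigma_{0}$, by Nash--Moser theory. The strongest version known to us is due to Sun \cite{S}, who uses the implicit function theorem in Banach spaces. There $\Sigma$ is a graph over $\Sigma_{0}$, small in a Sobolev norm of order greater than $(n+7)/2$, and $g$ is close to $g_{0}$ in $C^{m}$ for a sufficiently large $m$. Both papers also prove differentiable dependence on the data, which we do not discuss. Closeness in $C^{0}$ allows the curvature to change by any amount. For example when $n\geq3$ the metrics of negative Ricci curvature are $C^{0}$-dense \cite{L}, so each nondegenerate solution yields one for such a metric.

\item The conclusions of Theorem 1 about $\Sigma$ are sharp when $n\geq3$. If $f$ is a $C^{s+1}$ diffeomorphism which is $C^{1}$-close to the identity, then $f^{*}g_{0}$ is of class $C^{s}$ and its solution $f^{-1}(\Sigma_{0})$ need be no better than $C^{s+1}$. Also, $\cV_{\delta}$ cannot be replaced by a small $C^{1}$ neighbourhood. To see this, let $f$ rotate the sphere of radius $\rho$ about a point of $\Sigma_{0}$ through an angle $\omega(\rho)$, in a plane spanned by a tangent and a normal vector. Take $\omega=\pi/2$ near $0$, with small support and with $|\rho\,\omega'(\rho)|$ small. Then $f^{*}g_{0}$ is as close as we like to $g_{0}$ in $C^{0}$, but its solution $f^{-1}(\Sigma_{0})\in\cV_{\delta}$ is tangent to a normal vector of $\Sigma_{0}$.

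\item He and Salm \cite{HS} consider degenerate solutions for which the first nonzero coefficient in the expansion of $\phi$ has no zeros. When $N^{3/2}$ is trivial they deform these to nondegenerate solutions along specially chosen paths of metrics. Theorem 2 shows that no degenerate solution can follow all changes of the metric. As they note, degeneracy is forced if $3c_{1}(N)\neq0$. Theorem 2 concerns smooth branch sets, and we do not know whether a degenerate solution always persists if the branch set is allowed to become singular.

\item Our starting point is that $\real z^{3/2}$ can be viewed as a harmonic map to a tripod. Harmonic maps to trees were studied by Gromov and Schoen \cite{GS}. Wolf \cite{W} used them to construct quadratic differentials, which is the case $n=2$ of our problem, and He, Wentworth and Zhang \cite{HWZ} related them to two-valued harmonic 1-forms on 3-manifolds. We describe such maps by the differential inequalities of Conti, Terracini and Verzini \cite{CTV}. Our Lemma 4 is a version, for measurable coefficients, of the clean-up lemma of Caffarelli and Lin \cite{CL}.

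\item For smooth coefficients there are earlier regularity theorems for sets of this kind. Krummel \cite{K} studied analyticity of branch sets of constant frequency, and Li, Parise and Zhang \cite{LPZ} proved smoothness of the branch set of a two-valued harmonic spinor near points of frequency $1/2$. Ognibene and Velichkov \cite{OV} proved $C^{1,\alpha}$ regularity of triple junctions of harmonic maps to trees; see also the recent preprint \cite{TJ}. What we need is a theory which is uniform under $L^{\infty}$-small changes of the coefficients and which gives the exact H\"older exponent. The gain of one derivative is analogous to the result of Koch, R\"uland and Shi \cite{KRS} for the thin obstacle problem. Our use of polynomial approximations follows a familiar scheme, used for thin free boundaries by De Silva and Savin \cite{DS}.
\end{enumerate}

The proof of Theorem 1 uses no infinite-dimensional implicit function theorem. Near $\Sigma_{0}$ we replace $\phi$ by a section of a bundle of tripods. The branch set then disappears from the list of unknowns, and the problem obeys a maximum principle. We solve it by the Schwarz alternating method and recover $\Sigma$ as the set where the three legs meet. Section 2 contains the local analysis and Section 3 the global argument. Theorem 2 is proved in Section 4. It rests on Donaldson's formula for the derivative of $\bA$, which we use to show that $\bA$ is approximately a holomorphic function of the displacement of $\Sigma$ at each point. A zero of $\bB$ is a critical point of this function, and a winding number gives the obstruction.

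\section{Analytical foundations}

We use freely the De Giorgi--Nash--Moser and Schauder theories for scalar equations in divergence form \cite[Chapter 8]{GT}. The letter $C$ denotes constants which may change from one occurrence to the next.

\subsection{The flat model}

Write points of $\bR^{n}=\bC\times\bR^{n-2}$ as $y=(z,t)$, and call $\{z=0\}$ the {\it axis}. Let $B_{\rho}$ be the ball of radius $\rho$ about the origin, and $V$ the flat line bundle on the complement of the axis with holonomy $-1$. Let $\cP_{m}$ be the space of complex-valued polynomials on $\bR^{n}$ of degree at most $m$, with a fixed norm $\|\ \|$. We have
$$\Delta(z^{1/2}\psi)=z^{-1/2}\cD\psi,\qquad\mbox{where}\quad \cD\psi=z\Delta\psi+2\frac{\partial\psi}{\partial\bar z}.$$

\begin{lem}
\begin{enumerate}
\item For $m\geq1$ the operator $\cD$ maps $\cP_{m}$ onto $\cP_{m-1}$.
\item If $\psi\in\cP_{m}$ and $\real(z^{1/2}\psi)$ vanishes on an open set, then $\psi=0$.
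\item Let $w$ be a harmonic section of $V$ over $B_{1}$ minus the axis, with $|w|\leq1$. For each $m\geq0$ there is a $\psi\in\cP_{m}$ with $\cD\psi=0$, $\|\psi\|\leq C_{m}$ and
$$|w-\real(z^{1/2}\psi)|\leq C_{m}|y|^{m+3/2}.$$
If $w=o(|z|^{1/2})$ along the axis near $0$, then $\psi$ vanishes on the axis.
\end{enumerate}
\end{lem}

{\bf Proof.} The first item follows by induction on $|\alpha|$ from
$$\cD(z^{i}\bar z^{j}t^{\alpha})=(4i+2)j\,z^{i}\bar z^{j-1}t^{\alpha}+z^{i+1}\bar z^{j}\Delta t^{\alpha}.$$
In the second item we would have $z\psi^{2}=\bar z\bar\psi^{2}$. If $\psi\neq0$ then $z$ divides one side an odd number of times and the other an even number.

For the third item, the axis has capacity zero, so $w$ has locally finite energy. Separation of variables, or the series for the Green's function in \cite[Section 2.1]{D}, gives near the origin a convergent expansion
$$w=\real\sum_{j,k\geq0}a_{jk}(t)z^{j+1/2}|z|^{2k},$$
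with smooth coefficients and with bounds depending only on $\sup|w|$. Expanding the $a_{jk}$ in Taylor series gives $\psi$, and $\psi(0,t)$ is a Taylor polynomial of $a_{00}$. Each homogeneous part of the expansion is harmonic, so $\cD\psi=0$ by the second item. \done

\subsection{Harmonic maps to a tripod}

Let $T$ be the union of three half-lines $T_{1},T_{2},T_{3}$, the {\it legs}, joined at a vertex $o$, with its path metric $d$. Write $|p|=d(p,o)$. Let $p_{j}$ be $|p|$ if $p\in T_{j}$ and $0$ otherwise, so that $T$ is embedded in $\bR^{3}$. A {\it line} is a union of two legs. Set $\beta_{j}(p)=2p_{j}-|p|$. Then
\begin{equation}\label{dmax}
d(p,q)=\max_{j}\,(\beta_{j}(p)-\beta_{j}(q)),
\end{equation}
and the maximum is attained by $j$ whenever $\beta_{j}(p)>\max(0,\beta_{j}(q))$.

Let $L=\dive(a\nabla\,\cdot\,)$, where $a$ is a measurable, symmetric, bounded and uniformly positive matrix. Up to a positive factor, the Laplacian of a metric has this form in coordinates. We say that a continuous $W^{1,2}_{\rm loc}$ map $u$ to $T$ is {\it $L$-harmonic} if, for each $j$,
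$$L\beta_{j}(u)\leq0\ \mbox{ everywhere},\qquad L\beta_{j}(u)=0\ \mbox{ on }\{\beta_{j}(u)>0\}.$$
The components $u_{j}=\beta_{j}(u)_{+}$ are then subsolutions. A map with values in the line $T_{1}\cup T_{2}$ is $L$-harmonic exactly when $\beta_{1}(u)=-\beta_{2}(u)$ is a solution of $L$.

\begin{lem}
A map which minimises $\int\sum_{j}a(\nabla u_{j},\nabla u_{j})$, for given boundary values, is $L$-harmonic.
\end{lem}

{\bf Proof.} For each $j$ the integrand equals $a(\nabla\beta_{j}(u),\nabla\beta_{j}(u))$ almost everywhere. Let $\chi\geq0$ be a test function and $\tau>0$. Moving $u(y)$ a distance $\tau\chi(y)$ towards the infinite end of $T_{j}$ replaces $\beta_{j}(u)$ by $\beta_{j}(u)+\tau\chi$. So $L\beta_{j}(u)\leq0$. Replacing $u_{j}$ by $(u_{j}-\tau\chi)_{+}$ shows that $Lu_{j}\geq0$.

It remains to prove continuity. Supersolutions are locally bounded below, so $|u|=\max_{j}(-\beta_{j}(u))$ is locally bounded. By the weak Harnack inequality every point $x$ is a Lebesgue point of each $\beta_{j}(u)$, and the Lebesgue value is the essential lower limit at $x$. So $u$ has a Lebesgue value $p\in T$ at $x$, and by (\ref{dmax}) the essential upper limit of $d(p,u)$ at $x$ is zero. \done

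Minimisers exist by the direct method. The next lemma is the basis of everything in Sections 2 and 3.

\begin{lem}
Let $u$ be $L$-harmonic and let $\bar L=\dive(\bar a\nabla\,\cdot\,)$ be a second operator. Let $U$ be a continuous $W^{1,2}_{\rm loc}$ map to $T$, and $e\geq0$ a function, such that for each $j$ we have $\bar L\beta_{j}(U)\leq e$ everywhere and $\bar L\beta_{j}(U)\geq-e$ on $\{\beta_{j}(U)>0\}$. Then $d=d(u,U)$ satisfies
$$Ld\geq-e+\dive f\quad\mbox{on }\{d>0\},$$
for a vector field $f$ with $|f|\leq|a-\bar a||\nabla U|$.
\end{lem}

{\bf Proof.} The set $\{d>0\}$ is covered by the open sets
$$O_{j}=\{\beta_{j}(u)>\max(0,\beta_{j}(U))\},\qquad O_{j}'=\{\beta_{j}(U)>\max(0,\beta_{j}(u))\}.$$
On $O_{j}$ we have $d=\beta_{j}(u)-\beta_{j}(U)$ and $L\beta_{j}(u)=0$, so the inequality holds with $f=-(a-\bar a)\nabla\beta_{j}(U)$. On $O'_{j}$ we have $d=\beta_{j}(U)-\beta_{j}(u)$, and it holds with $f=(a-\bar a)\nabla\beta_{j}(U)$. The only possible overlaps are $O_{i}\cap O'_{j}$ with $i\neq j$. There $\beta_{i}(U)=-\beta_{j}(U)$, so the two definitions of $f$ agree. \done

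The usual upper bounds for subsolutions are proved with test functions $\chi^{2}(d-k)_{+}$ for $k>0$. So they apply to any continuous $d\geq0$ in $W^{1,2}$ which satisfies $Ld\geq\dive f$ on $\{d>0\}$. They are
\begin{equation}\label{local}
\sup_{B_{\rho}}d\leq C\Big(\rho^{-n}\int_{B_{2\rho}}d^{2}\Big)^{1/2}+C\rho\sup|f|
\end{equation}
and, on a compact domain $\Omega$ with boundary,
\begin{equation}\label{maxp}
\sup_{\Omega}d\leq\sup_{\partial\Omega}d+C_{\Omega}\sup|f|.
\end{equation}

\begin{lem}
There is a $\gamma_{1}>0$ with the following property. Let $\ell$ be an affine function with $|\nabla\ell|=1$, viewed as a map to $T_{1}\cup T_{2}$ by means of $\beta_{1}$. Suppose that $u$ is $L$-harmonic and that $|a-I|\leq\gamma_{1}$ and $d(u,\ell)\leq\gamma_{1}$ on $B_{1}$. Then $u(B_{1/2})\subset T_{1}\cup T_{2}$, and $u$ is not constant on any open subset of $B_{1/2}$.
\end{lem}

{\bf Proof.} We claim that there are $\theta,\eta\in(0,1/4)$ and $C$ such that, if $d(u,\ell)\leq\gamma\leq\eta$ and $|a-I|\leq\eta\gamma$ on $B_{1}$, then there is an affine $\ell'$ with $|\nabla\ell'-\nabla\ell|\leq C\gamma$ and $d(u,\ell')\leq\theta\gamma/2$ on $B_{\theta}$.

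Consider a sequence of such data with $\eta\rightarrow0$. The functions
$$w_{1}=(\beta_{1}(u)-\ell)/\gamma,\qquad w_{2}=(\beta_{2}(u)+\ell)/\gamma$$
are bounded by $1$ and satisfy $Lw_{i}\leq\dive f_{i}$ with $|f_{i}|\leq\eta$. By Caccioppoli's inequality they converge, along a subsequence, in $L^{2}_{\rm loc}$ and weakly in $W^{1,2}_{\rm loc}$. The limits are superharmonic. The sum $w_{1}+w_{2}=-2u_{3}/\gamma$ is bounded and is supported in $\{|\ell|\leq\gamma\}$, so it tends to zero in $L^{2}$. Hence the limit $w$ of $w_{1}$ is harmonic.

Put $\ell'=\ell+\gamma(w(0)+\nabla w(0)\cdot y)$. Since $d(u,\ell')\leq|\beta_{1}(u)-\ell'|+2u_{3}$, Lemma 3 and (\ref{local}) give
$$\sup_{B_{\theta}}d(u,\ell')\leq(C\theta^{2}+o(1))\gamma,$$
with $C$ independent of $\theta$. This proves the claim, for a small fixed $\theta$.

Now fix $\gamma\leq\eta$ with $C\gamma\leq1/2$, and let $\gamma_{1}=\eta\gamma/2$. For any $x\in B_{1/2}$ we can apply the claim repeatedly, rescaling the domain and $T$ at each step. We get affine maps $\ell_{k}$ to $T_{1}\cup T_{2}$ with $0<|\nabla\ell_{k}|\leq(3/2)^{k}$ and $d(u,\ell_{k})\leq\gamma|\nabla\ell_{k}|\theta^{k}/2$ on $B(x,\theta^{k}/2)$. The right side tends to zero, so $u(x)\in T_{1}\cup T_{2}$. Since $\gamma<1$, the map $u$ is not constant on any of these balls. \done

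\subsection{Variable coefficients}

Define $Y:\bC\rightarrow T$ by letting $Y(\zeta)$ be the point of $T_{j}$ at distance $|\real\zeta^{3/2}|$ from $o$ when $|\arg\zeta-2\pi j/3|\leq\pi/3$. Thus $\bC$ is divided into three {\it sectors} by three {\it walls}. The function $\beta_{j}(Y)$ is a branch of $\real\zeta^{3/2}$ on the complement of the wall opposite the $j$th sector, and it equals $-|\real\zeta^{3/2}|$ near that wall.

We approximate $u$ by maps $Y\Phi=Y\circ\Phi$ with $\Phi\in\cP_{m}$. Let $\bar a$ be a real symmetric matrix whose entries are polynomials of degree less than $m$. We have
$$\bar L(\Phi^{3/2})={\textstyle\frac32}\Phi^{-1/2}Q(\Phi),\qquad Q(\Phi)=\Phi\bar L\Phi+{\textstyle\frac12}\bar a(\nabla\Phi,\nabla\Phi),$$
where $\bar a$ is extended to be complex bilinear. Call $\Phi$ {\it admissible} if the polynomial $Q(\Phi)$ has no terms of degree less than $m$. When $\bar a=I$ we have $Q(z)=0$, and the derivative of $Q$ at $z$ is $\cD$.

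Suppose that $\Phi$ is close to $z$ and $\bar a$ is close to $I$. We record two facts.

First, Lemma 3 applies to $U=Y\Phi$ with $e=\frac32|\Phi|^{-1/2}\sup_{B_{1}}|Q(\Phi)|$. Indeed the opposite wall contributes a negative measure to $\bar L\beta_{j}(U)$, and the set $\{\Phi=0\}$ contributes nothing since $\nabla U$ is bounded. Integrating in the direction of $\real z$ expresses $e$ as the divergence of a vector field bounded by $C\sup|Q(\Phi)|$. So for $\theta\leq1/4$ the estimate (\ref{local}) gives
\begin{equation}\label{nonconc}
\sup_{B_{\theta}}d(u,Y\Phi)\leq C\Big(\theta^{-n}\int_{B_{2\theta}}d(u,Y\Phi)^{2}\Big)^{1/2}+C\sup_{B_{1}}\big(|a-\bar a|+|Q(\Phi)|\big).
\end{equation}

Second, on small balls away from the axis $Y\Phi$ is close to a nonconstant affine map to a line. So Lemma 4 applies on any given compact subset of $B_{1}$ which misses the axis, once $\|\Phi-z\|$, $|a-I|$ and $d(u,Y\Phi)$ are small enough. It shows that $u$ uses only the two adjacent legs near each wall. Thus on that subset $u$ corresponds to a section $\phi$ of $V$, with $L\phi=0$ and $|\phi-\real\Phi^{3/2}|=d(u,Y\Phi)$.

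\begin{prop}
Let $m\geq1$ and $0\leq s<m$. There are $\theta,\eta\in(0,1/4)$ and $C$ with the following property. Suppose that $u$ is $L$-harmonic on $B_{1}$, that $\Phi\in\cP_{m}$ is admissible, and that
$$\|\Phi-z\|+\|\bar a-I\|\leq\eta,\qquad\sup_{B_{1}}d(u,Y\Phi)\leq\gamma\leq\eta,\qquad\sup_{B_{1}}\big(|a-\bar a|+|Q(\Phi)|\big)\leq\eta\gamma.$$
Then there is an admissible $\Phi'\in\cP_{m}$ with $\|\Phi'-\Phi\|\leq C\gamma$ and
$$\sup_{B_{\theta}}d(u,Y\Phi')\leq{\textstyle\frac1{100}}\theta^{s+3/2}\gamma.$$
\end{prop}

{\bf Proof.} Consider a sequence of such data with $\eta\rightarrow0$. On each compact set off the axis we eventually have sections $(\phi-\real\Phi^{3/2})/\gamma$ of $V$. They are bounded by $1$ and solve equations whose right sides tend to zero. A subsequence converges locally uniformly to a harmonic section $w$ with $|w|\leq1$. Let $\psi\in\cP_{m}$ be the polynomial given by Lemma 1(3).

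Since $\cD\psi=0$ we have $Q(\Phi+\frac23\gamma\psi)=Q(\Phi)+o(\gamma)$. By Lemma 1(1) and the finite-dimensional implicit function theorem there is an admissible
$$\Phi'=\Phi+{\textstyle\frac23}\gamma\psi+o(\gamma),$$
and it has $Q(\Phi')=o(\gamma)$. As $Y$ is locally Lipschitz, the functions $d(u,Y\Phi')/\gamma$ are uniformly bounded on $B_{1}$. Off the axis they converge to $|w-\real(z^{1/2}\psi)|$. So (\ref{nonconc}), applied to $\Phi'$, gives
$$\sup_{B_{\theta}}d(u,Y\Phi')\leq(C\theta^{m+3/2}+o(1))\gamma,$$
with $C$ independent of $\theta$. Choosing $\theta$ with $C\theta^{m-s}<1/100$ proves the result. \done

We first use this with $m=1$, $s=0$ and $\bar a=I$. Write $\eta_{0}$ for the constant $\eta$ in this case, and $\vartheta$ for $\theta/2$. A {\it model} is a nonconstant affine map $\Phi:\bR^{n}\rightarrow\bC$ with $\nabla\Phi\cdot\nabla\Phi=0$. In suitable Euclidean coordinates it is $\lambda z$, where $\lambda=\lambda(\Phi)>0$. Its axis is the set $\{\Phi=0\}$. We call $\Phi$ a {\it $\gamma$-model} for $u$ on $B(x,\rho)$ if its axis meets this ball and
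$$\sup_{B(x,\rho)}d(u,Y\Phi)\leq\gamma(\lambda\rho)^{3/2}.$$
A {\it triple point} of $u$ is a point such that the image of each of its neighbourhoods meets all three open legs. The triple points form a closed set $\Sigma$.

\begin{prop}
There are $\gamma_{2}>0$ and $C$, depending only on $n$, with the following property. Suppose that $\gamma\leq\gamma_{2}$, that $|a-I|\leq\eta_{0}\gamma$, and that $\Phi$ is a $\gamma$-model on $B(x,\rho)$ for an $L$-harmonic map $u$.
\begin{enumerate}
\item Each $x'\in\Sigma\cap B(x,\rho/2)$ is within $C\gamma\rho$ of the axis of $\Phi$, and $u$ has a $\gamma/2$-model $\Phi'$ on $B(x',\vartheta\rho)$ with $|\Phi'-\Phi|\leq C\gamma\lambda\rho$ on $B(x,\rho)$.
\item Each point of the axis in $B(x,\rho/2)$ is within $C\gamma\rho$ of $\Sigma$.
\item Each $y\in B(x,\rho/4)\setminus\Sigma$ is the centre of a ball, of radius comparable to $\min(\rho,\dist(y,\Sigma))$, on which $u$ takes values in a line and is nowhere locally constant. Also $|u(y)|\leq C\lambda^{3/2}\rho^{1/2}\dist(y,\Sigma)$.
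\end{enumerate}
\end{prop}

{\bf Proof.} Fix $\omega=\min(\eta_{0},\vartheta)/100$, and take $\gamma_{2}$ much smaller than $\omega$. Let $x'\in B(x,\rho/2)$.

(i) If $x'$ is at least $\omega\rho$ from the axis, then by Lemma 4 the map $u$ takes values in a line, and is nowhere locally constant, on a ball about $x'$ of radius comparable to $\rho$. In particular $x'\notin\Sigma$.

(ii) If $x'$ is within $\omega\rho$ of the axis, then Proposition 1 applies on $B(x',\rho/2)$, with $3\gamma$ in place of $\gamma$. It gives a $\gamma/2$-model $\Phi'$ on $B(x',\vartheta\rho)$ with $|\Phi'-\Phi|\leq C\gamma\lambda\rho$.

Put $\rho_{k}=\vartheta^{k}\rho$. If $x'\in\Sigma$ then (ii) applies at every scale. We get $\gamma$-models $\Phi_{k}$ on $B(x',\rho_{k})$ whose dilation factors satisfy $|\lambda_{k+1}/\lambda_{k}-1|\leq C\gamma$. Since $|\Phi_{k}(x')|\leq\lambda_{k}\rho_{k}\rightarrow0$, summing the increments gives $|\Phi(x')|\leq C\gamma\lambda\rho$. This proves the first item.

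For the second item, start at a point $x_{0}$ of the axis. Apply (ii), move to the nearest point $x_{1}$ on the axis of the new model, and repeat. Then $|x_{k+1}-x_{k}|\leq C\gamma\rho_{k}$, so the $x_{k}$ converge to a point within $C\gamma\rho$ of $x_{0}$. Every neighbourhood of the limit contains a ball carrying a $\gamma$-model whose axis passes close to the centre. So the limit is a triple point.

In the third item we may assume, by (i), that $y$ is within $\omega\rho$ of the axis. Let $x'$ be a nearest point of $\Sigma$, so that $|y-x'|\leq2\omega\rho$ by the second item. Choose $k\geq1$ with $\rho_{k+1}/4<|y-x'|\leq\rho_{k}/4$. If $y$ were within $\omega\rho_{k}$ of the axis of $\Phi_{k}$, the second item would give a point of $\Sigma$ nearer than $x'$. So (i) applies to $\Phi_{k}$. Finally
$$|u(y)|\leq C(\lambda_{k}\rho_{k})^{3/2}\leq C\lambda^{3/2}\rho^{1/2}\rho_{k},$$
since $\lambda_{k}\leq(1+C\gamma)^{k}\lambda$. \done

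So far the coefficients have only been measurable. We now bring in their regularity.

\begin{prop}
There is a $\gamma_{3}\leq\gamma_{2}$, depending only on $n$, such that the following holds. In Proposition 2 suppose that $\gamma\leq\gamma_{3}$ and that $a\in C^{s}$, where $s>0$ is not an integer. Then in $B(x,\rho/4)$ the set $\Sigma$ is a $C^{s+1}$ submanifold of codimension 2, and $\nabla u$ is locally bounded. At each point $x'$ of this submanifold
$$d(u(y),Y\Phi(y))=o(|y-x'|^{3/2}),$$
where $\Phi$ is a nonconstant affine map vanishing at $x'$ with $a(x')(\nabla\Phi,\nabla\Phi)=0$. The local $C^{s+1}$ bounds for $\Sigma$ depend only on $s$, $\rho$ and the $C^{s}$ norm of $a$.
\end{prop}

{\bf Proof.} Normalise the given model to have $\lambda=1$. Let $m$ be the integer with $m-1<s<m$.

{\it Step 1.} Take a point of $\Sigma\cap B(x,\rho/2)$ as origin, and make a linear change of coordinates, differing from the identity by $O(\gamma)$, so that $a(0)=I$. In the new coordinates we still have a $C\gamma$-model on a ball about $0$, and we choose $\gamma_{3}$ so that $C\gamma_{3}\leq\gamma_{2}$. Now iterate Proposition 2(1). At each step we may take the accuracy of the new model to be the larger of half the previous accuracy and $\eta_{0}^{-1}\sup|a-I|$, where the supremum is over the new ball. So the accuracy tends to zero.

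Let $\gamma_{*}$ be a small number, depending on $s$. Let $\bar a$ be the Taylor polynomial of $a$ at $0$ of degree $m-1$. After passing to a small enough scale, and rescaling and rotating, we can suppose that $z$ is a $\gamma_{*}/2$-model on $B_{1}$ and that
$$\|\bar a-I\|\leq\gamma_{*}^{2},\qquad|a-\bar a|\leq\gamma_{*}^{2}|y|^{s}.$$
The number of steps needed is uniform in the chosen point of $\Sigma$. By the implicit function theorem there is an admissible $\Phi_{0}\in\cP_{m}$ with $\|\Phi_{0}-z\|\leq C\gamma_{*}^{2}$.

{\it Step 2.} Let $\theta,\eta$ be the constants of Proposition 1 for $m$ and $s$. We construct admissible $\Phi_{k}\in\cP_{m}$ such that, on $B_{\theta^{k}}$,
\begin{equation}\label{iter}
d(u,Y\Phi_{k})\leq\gamma_{*}\theta^{k(s+3/2)},\qquad|\Phi_{k+1}-\Phi_{k}|\leq C\gamma_{*}\theta^{k(s+1)}.
\end{equation}
Suppose that $\Phi_{0},\dots,\Phi_{k}$ have been found. The coefficients of degree $j$ in $\Phi_{i+1}-\Phi_{i}$ are $O(\gamma_{*}\theta^{i(s+1-j)})$. Since $j\leq m<s+1$ these are summable, and $\|\Phi_{k}-z\|\leq C\gamma_{*}$. Thus
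$$Q(\Phi_{k})=\cD(\Phi_{k}-z)+O(\gamma_{*}^{2}).$$
The first term on the right has degree less than $m$, while the left side has no terms of such degree. Hence $|Q(\Phi_{k})|\leq C\gamma_{*}^{2}\theta^{km}$ on $B_{\theta^{k}}$.

The rescaled polynomial $\theta^{-k}\Phi_{k}(\theta^{k}y)$ is within $C\gamma_{*}$ of $z+c_{k}$, where $c_{k}=\theta^{-k}\Phi_{k}(0)$. We claim that $|c_{k}|\leq C\gamma_{*}$, with $C$ independent of $k$. If this holds for $k-1$ then $|c_{k}|\leq C'\gamma_{*}/\theta<1$. So $z+c_{k}$ is a $C\gamma_{*}$-model on $B_{1}$ for the rescaled map. As $0$ is a triple point, the claim follows from Proposition 2(1).

If $\gamma_{*}$ is small, Proposition 1 therefore applies to the rescaled data, with $\gamma=\gamma_{*}\theta^{ks}$. It produces $\Phi_{k+1}$.

Let $k\rightarrow\infty$ in (\ref{iter}) and return to the original coordinates. For each $x'\in\Sigma\cap B(x,\rho/2)$ we obtain a polynomial $\Phi_{x'}\in\cP_{m}$, vanishing at $x'$, such that near $x'$
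\begin{equation}\label{jets}
d(u(y),Y\Phi_{x'}(y))\leq C|y-x'|^{s+3/2}.
\end{equation}
These polynomials are uniformly bounded. The derivative of $\Phi_{x'}$ at $x'$ is uniformly bounded away from zero, and it is isotropic for $a(x')$ by admissibility. This gives the stated leading term. It also gives $|u|\leq C\dist(\cdot,\Sigma)^{3/2}$, so $\nabla u$ is bounded by Proposition 2(3) and the Schauder estimates.

{\it Step 3.} We claim that if $x',x''\in\Sigma$ are a small distance $\tau$ apart then
\begin{equation}\label{whitney}
|\Phi_{x'}-\Phi_{x''}|\leq C\tau^{s+1}\quad\mbox{on }B(x',\tau).
\end{equation}
Rescale this ball to $B_{1}$, and let $\Phi',\Phi''$ be the rescaled polynomials. By (\ref{jets}) we have $d(Y\Phi',Y\Phi'')\leq C\tau^{s}$. If the claim fails there is a sequence with $\tau\rightarrow0$ and $\|\Phi'-\Phi''\|/\tau^{s}\rightarrow\infty$. Along a subsequence $\Phi'$ and $\Phi''$ converge to models for the same constant metric. The limits have the same composite with $Y$, so they are equal, say to $\Phi$. The quotients $(\Phi'-\Phi'')/\|\Phi'-\Phi''\|$ then converge, along a further subsequence, to a nonzero polynomial $\psi$ with $\real(\Phi^{1/2}\psi)=0$ on an open set. This contradicts Lemma 1(2).

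By (\ref{whitney}) and Whitney's extension theorem \cite[Chapter VI]{St}, there is locally a complex-valued $C^{s+1}$ function whose Taylor polynomial at each $x'\in\Sigma$ is $\Phi_{x'}$. Near $\Sigma$ its zero set $Z$ is a $C^{s+1}$ submanifold of codimension 2 containing $\Sigma$.

Suppose that $y\in Z\setminus\Sigma$ is at a small distance $\tau$ from $\Sigma$, and let $x'\in\Sigma$ be a nearest point. In coordinates with $a(x')=I$, the linear part of $\Phi_{x'}$ is an $o(1)$-model on $B(x',4\tau)$, and $y$ is within $o(\tau)$ of its axis. By Proposition 2(2) the point $y$ is within $o(\tau)$ of $\Sigma$, which is a contradiction. So $Z=\Sigma$ in a uniform neighbourhood of $\Sigma$. \done

\section{Global theory}

In this section $\Sigma_{0}$ is nondegenerate, $\phi_{0}$ is its harmonic section, and $r$ is the distance to $\Sigma_{0}$. We assume throughout that $\sup|g-g_{0}|+|h-h_{0}|<\eps$.

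\subsection{Weak solutions}

We have $\phi_{0}=\real(\bB\zeta^{3/2})+O(r^{2})$, and the derivative of the remainder is $O(r)$. So we can fix $r_{0}$ such that, for $0<r\leq2r_{0}$, the zero set of $\phi_{0}$ meets each normal circle transversely in three points. Locally it consists of three walls separating three sectors. The sectors form a triple cover of $\Sigma_{0}$, and so they label the legs of a flat bundle of tripods $\cT$ over the tube.

Let $u_{0}$ be the section of $\cT$ whose value at $y$ lies at distance $|\phi_{0}(y)|$ along the leg belonging to the sector of $y$. It is Lipschitz, and it is harmonic for $g_{0}$ by the reasoning which we applied to $Y\Phi$.

Put $\Omega=\{r<r_{0}\}$ and $\Omega'=\{r\leq r_{0}/2\}$. Represent $h$ by a smooth closed $E$-valued 1-form $\xi_{h}$ which vanishes for $r\leq2r_{0}$ and depends linearly on $h$. Harmonic sections of $E_{+}$ then become sections $\phi$ of $E$ with
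\begin{equation}\label{eqn}
\dive_{g}(\nabla\phi+\xi_{h})=0.
\end{equation}

We next compare $E$ and $\cT$ over $\overline\Omega\setminus\Sigma_{0}$. Let $l_{y}\subset\cT_{y}$ be the line formed by the legs of the two sectors adjacent to the wall nearest $y$. Let $\iota:E_{y}\rightarrow l_{y}$ be the isometry which takes $\phi_{0}$ to $u_{0}$ near $y$. Let $\pi:\cT_{y}\rightarrow E_{y}$ be the nearest-point projection to $l_{y}$ followed by $\iota^{-1}$. The nearest wall changes in the middle of a sector, but $\phi_{0}$ does not vanish there. So there is an $\eta_{1}>0$ such that, for $r_{0}/4\leq r\leq r_{0}$ and on values within $\eta_{1}$ of $\phi_{0}$ or $u_{0}$, the maps $\iota$ and $\pi$ are well defined and locally constant in flat trivialisations. They do not increase distances.

A {\it weak solution} for $(g,h)$ is a pair $(u,\phi)$ such that
\begin{itemize}
\item $u$ is a $g$-harmonic section of $\cT$ over $\Omega$;
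\item $\phi$ solves (\ref{eqn}) on $M\setminus\Omega'$ and $|\phi-\phi_{0}|\leq\eta_{1}$;
\item $u=\iota\phi$ on $\Omega\setminus\Omega'$.
\end{itemize}
The pointwise distance $d$ between two such pairs is a well-defined function on $M$.

\begin{lem}
There are constants $\kappa<1$ and $C$, independent of $g$, with the following property. If $w$ is a $W^{1,2}$ section of $E$ over $M\setminus\Omega'$ and $\dive_{g}(\nabla w+\xi)=0$, then
$$\sup_{M\setminus\Omega'}|w|\leq\sup_{\partial\Omega'}|w|+C\sup|\xi|,\qquad\sup_{\partial\Omega}|w|\leq\kappa\sup_{\partial\Omega'}|w|+C\sup|\xi|.$$
\end{lem}

{\bf Proof.} Regard $w$ as an odd function on the double cover defined by $E$. The first inequality is the maximum principle. For the second, subtract the solution with zero boundary values, so as to reduce to $\xi=0$. Let $\mu=\sup_{\partial\Omega'}|w|$. Then $\mu\pm w$ are non-negative solutions. They equal $\mu$ at some point of each lifted meridian of $\partial\Omega$, because $w$ is odd. By Harnack's inequality they are at least $(1-\kappa)\mu$ along the whole meridian, for a uniform $\kappa<1$. \done

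\begin{prop}
If $\eps$ is small there is exactly one weak solution for $(g,h)$. If the weak solution for $(\tilde g,\tilde h)$ has gradient bounded by $K$, then the distance between the two satisfies
\begin{equation}\label{stab}
\sup_{M}d\leq C(1+K)\big(\sup|g-\tilde g|+|h-\tilde h|\big).
\end{equation}
In particular the weak solution is within $C\eps$ of $(u_{0},\phi_{0})$.
\end{prop}

{\bf Proof.} Write $e$ for $(1+K)(\sup|g-\tilde g|+|h-\tilde h|)$. Lemma 3, the estimate (\ref{maxp}) and Lemma 5 give
$$\sup_{\Omega}d\leq\sup_{\partial\Omega}d+Ce\leq\kappa\sup_{\partial\Omega'}d+Ce.$$
Since $\partial\Omega'\subset\Omega$, this and the first inequality of Lemma 5 prove (\ref{stab}). When the data are equal there are no error terms and no gradient bound is needed, so we also have uniqueness.

For existence, let $X$ be the set of sections $f$ of $E$ over $\partial\Omega$ with $|f-\phi_{0}|\leq\eta_{1}/2$ and with $H^{1/2}$ norm at most a large constant $K_{1}$. It is complete in the $L^{\infty}$ metric. For $f\in X$ let $u_{f}$ be an energy-minimising section of $\cT$ over $\Omega$ with boundary values $\iota f$. By Lemmas 2 and 3 it is unique, and
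$$d(u_{f},u_{0})\leq\sup|f-\phi_{0}|+C\eps,\qquad d(u_{f},u_{f'})\leq\sup|f-f'|.$$
Let $\phi_{f}$ solve (\ref{eqn}) on $M\setminus\Omega'$ with boundary values $\pi u_{f}$, and let $F(f)$ be its restriction to $\partial\Omega$. Lemma 5 gives
$$|F(f)-\phi_{0}|\leq\kappa\sup|f-\phi_{0}|+C\eps,\qquad|F(f)-F(f')|\leq\kappa\sup|f-f'|.$$
Caccioppoli's inequality near $\partial\Omega$ bounds the $H^{1/2}$ norm of $F(f)$ independently of $K_{1}$. So, for small $\eps$, the map $F$ is a contraction of $X$. Let $f$ be its fixed point and $(u,\phi)=(u_{f},\phi_{f})$. This pair is within $C\eps$ of $(u_{0},\phi_{0})$.

It remains to check that $u=\iota\phi$ on $\Omega\setminus\Omega'$. On this region the function $d(u(y),l_{y})$ is locally either zero or a component $u_{j}$, so it is a subsolution. It vanishes on $\partial\Omega$ by construction and on $\partial\Omega'$ by Lemma 4. Hence it vanishes identically. So $u=\iota\pi u$, and $\pi u$ solves (\ref{eqn}) on $\Omega\setminus\Omega'$. It has the same boundary values as $\phi$ on both boundaries, and therefore $\pi u=\phi$. \done

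\subsection{The branch set}

We now prove all of Theorem 1 except uniqueness. Given $\delta$, choose $\gamma\leq\gamma_{3}$ much smaller than $\delta$, and then $\rho_{0}$ much smaller than $\delta^{3}$. If $\rho_{0}$ is small enough the following holds in normal coordinates about each point of $\Sigma_{0}$: on $B_{\rho_{0}}$ the coefficients of the Laplacian of $g_{0}$ are within $\eta_{0}\gamma/2$ of $I$, and $u_{0}$ has a $\gamma/2$-model whose axis is the tangent plane of $\Sigma_{0}$.

By Proposition 4, if $\eps$ is small then Propositions 2 and 3 apply to $u$ on all these balls. Also Lemma 4 applies to $u$ where $r\geq\rho_{0}/8$. So the set $\Sigma$ of triple points is a closed $C^{s+1}$ submanifold, at Hausdorff distance at most $C(\gamma+\rho_{0})\rho_{0}$ from $\Sigma_{0}$. This gives (V1). It also gives (V2) for $\vartheta\rho_{0}/2\leq\rho\leq\delta^{2}$, because $\Sigma_{0}$ is smooth. For smaller $\rho$, property (V2) follows by iterating Proposition 2(1) and using Proposition 2(2).

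Near each point of $\Omega\setminus\Sigma$ the section $u$ takes values in a line, in which it is a nonconstant solution of the Laplace equation. Where $u=o$ it takes values in both legs, by the strong maximum principle, so the line is determined. The tangent lines to $\cT$ along $u$ therefore form a flat line bundle $E'$ over $\Omega\setminus\Sigma$, and $u$ defines a harmonic section of $E'$ with absolute value $|u|$. For $r\geq\rho_{0}$ the bundle $E'$ is identified with $E$. So $\phi$ extends to a solution of (\ref{eqn}) on $M\setminus\Sigma$. By Proposition 2(3) it satisfies $|\phi|\leq C\dist(\cdot,\Sigma)$, and by Proposition 3 it is nondegenerate.

Next suppose that $(g_{i},h_{i})\rightarrow(g,h)$ in $C^{s}$. The gradient of the limiting weak solution is bounded, so $u_{i}\rightarrow u$ uniformly by (\ref{stab}). Fix $k$. Each of these maps has a $\gamma/2$-model on the ball of radius $\vartheta^{k}\rho_{0}$ about each of its triple points, with $\lambda$ bounded below and with axis close to the centre. For large $i$, such a model for one of $u_{i},u$ is a $\gamma$-model for the other. Proposition 2(2) now shows that $\Sigma_{i}\rightarrow\Sigma$ in the Hausdorff metric. By the uniform bounds of Proposition 3, the convergence is in $C^{s'+1}$.

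Finally, apply this to the segment from $(g_{0},h_{0})$ to $(g,h)$. We get a $C^{1}$-continuous path of submanifolds from $\Sigma_{0}$ to $\Sigma$, inside $\{r<\delta^{3}\}$. Isotopy extension gives (V3). The inclusion of $\{r\geq\delta\}$ in $M\setminus\Sigma$ is then a homotopy equivalence, so $E'$ is the bundle obtained by transporting $E$. Thus $\Sigma\in\cV_{\delta}$ is a nondegenerate solution for $(g,h)$.

\

{\bf Remark.} Propositions 2 and 4 use no continuity of $g$. So for a metric which is only measurable there is still a unique weak solution, and its triple points form a closed set satisfying (V1) and (V2).

\subsection{Uniqueness}

Let $\Sigma\in\cV_{\delta}$ be any solution for $(g,h)$, with harmonic section $\phi$. We will show that, if $\delta$ and $\eps$ are small, $\phi$ comes from a weak solution whose set of triple points is $\Sigma$. By Proposition 4 this will complete the proof of Theorem 1.

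In $\Omega$ the function $|\phi|$ is continuous, vanishes on $\Sigma$ and is a subsolution elsewhere. So it is a subsolution throughout $\Omega$. Let $\rho_{*}$ be a small radius, to be fixed below. By (V1) and (V2), for $x\in\Sigma$ and $\rho\leq\rho_{*}$ we can choose a plane $\Pi(x,\rho)$ through $x$ which approximates $\Sigma$ in $B(x,\rho)$ to within $C(\delta+\rho_{*})\rho$. The circles linking these planes at comparable scales are homotopic in $M\setminus\Sigma$, and at very small scales they are meridians. So $E$ has holonomy $-1$ around all of them.

We use the following {\it compactness principle}. Take a sequence with $\delta,\eps,\rho_{*}\rightarrow0$. Rescale balls $B(x,\rho)$ to $B_{1}$, taking $\Pi(x,\rho)$ to the axis, and multiply the sections $\phi$ by constants so that they are uniformly bounded. Then a subsequence converges, locally uniformly off the axis, to a bounded harmonic section $w$ of $V$. Moreover $|\phi|\rightarrow|w|$ locally uniformly on all of $B_{1}$. This follows from the bound $w=O(|z|^{1/2})$ and from (\ref{local}), applied to $|\phi|$ on small balls centred on the axis.

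\

{\it Step 1. As $\delta,\eps\rightarrow0$ we have $\phi\rightarrow\phi_{0}$ locally uniformly off $\Sigma_{0}$, and $|\phi|\rightarrow|\phi_{0}|$ uniformly.}

We have $\sup_{\Omega}|\phi|\leq\sup_{\partial\Omega}|\phi|\leq\kappa\sup_{\partial\Omega'}|\phi|+C$, so $\phi$ is uniformly bounded. Any limit differs from $\phi_{0}$ by a bounded harmonic section of $E$ over $M\setminus\Sigma_{0}$. The absolute value of this difference extends to a subharmonic function on $M$, so it is constant, and the holonomy forces it to be zero. Uniform convergence of $|\phi|$ follows from (\ref{local}) as above.

\

{\it Step 2. Every limit $w$ in the compactness principle is $O(|z|^{3/4})$ near the axis.}

For $x\in\Sigma$ write $\mu(\rho)=\sup_{B(x,\rho)}|\phi|$. We claim that there is a fixed $\theta$ such that, when $\delta,\eps,\rho_{*}$ are small and $\rho\leq\rho_{*}$,
\begin{equation}\label{three}
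\mu(\theta\rho)>\theta^{3/4}\mu(\rho)\quad\Longrightarrow\quad\mu(\theta^{2}\rho)>\theta^{3/4}\mu(\theta\rho).
\end{equation}
By compactness it suffices to prove the conclusion for a harmonic section $w$ of $V$ with $|w|\leq1$ and $\sup_{B_{\theta}}|w|\geq\theta^{3/4}$. Lemma 1 gives $w=\real(cz^{1/2})+O(|y|^{3/2})$. For small $\theta$ it follows that $|c|\geq\theta^{1/4}/2$, and then that
$$\sup_{B_{\theta}}|w|\leq2|c|\theta^{1/2},\qquad\sup_{B_{\theta^{2}}}|w|\geq|c|\theta/2.$$
This proves (\ref{three}), since $\theta^{1/2}/4>\theta^{3/4}$.

If the hypothesis of (\ref{three}) ever held we would get $\mu(\theta^{k}\rho)\geq\theta^{3k/4}\mu(\rho)>0$ for all $k$. This contradicts $|\phi|\leq C\dist(\cdot,\Sigma)$. So $\mu(\theta\rho)\leq\theta^{3/4}\mu(\rho)$ for all $x\in\Sigma$ and $\rho\leq\rho_{*}$, and this uniform decay passes to the limit.

\

{\it Step 3. Models at all scales.}

Say that a model $\Phi$ {\it fits} on $B(x,\rho)$ if its axis is $\Pi(x,\rho)$ and
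$$\big||\phi|-|Y\Phi|\big|\leq\gamma(\lambda\rho)^{3/2}\quad\mbox{on }B(x,\rho).$$
We claim that there are constants $\theta<1/4$ and $C$ such that the following holds for each small $\gamma$, once $\delta,\eps,\rho_{*}$ are small enough. If $\Phi$ fits on $B(x,\rho)$ with $\rho\leq\rho_{*}$, then some $\Phi'$ fits on $B(x,\theta\rho)$, and $|\Phi'-\Phi|\leq C\gamma\lambda\rho$ on $B(x,\rho)$.

Pass to a limit, normalised so that $\Phi=z$. Then $||w|-|\real z^{3/2}||\leq\gamma$ on $B_{1}$. In each sector the set $\{|\real z^{3/2}|>\gamma\}$ is connected, so $w/\real z^{3/2}$ has constant sign on it. The signs in adjacent sectors agree. Otherwise, on a fixed ball across a wall, the harmonic function $w$ would be within $3\gamma$ of $\pm|\real z^{3/2}|$, which is impossible for small $\gamma$. So after a change of sign
\begin{equation}\label{signed}
|w-\real z^{3/2}|\leq3\gamma\quad\mbox{on }B_{1}.
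\end{equation}
Apply Lemma 1(3) to this difference, with $m=1$. By Step 2 the polynomial $\psi$ vanishes on the axis, and since $\cD\psi=0$ it is $bz$ for some $b=O(\gamma)$. Thus
$$w=\real((1+b)z^{3/2})+O(\gamma|y|^{5/2}).$$
For a small fixed $\theta$ we can take $\Phi'=(1+b)^{2/3}z$, moved by $o(1)$ so that its axis is $\Pi(x,\theta\rho)$. This proves the claim.

Now fix $\gamma$, much smaller than $\theta$, and then $\rho_{*}$. By Step 1, when $\delta$ and $\eps$ are small a slight perturbation of the model of $u_{0}$ fits on $B(x,\rho_{*})$. So for each $x\in\Sigma$ we get models $\Phi_{x,k}$ which fit on $B(x,\rho_{k})$, where $\rho_{k}=\theta^{k}\rho_{*}$. We regard $Y\Phi_{x,k}$ as a local section of $\cT$, using the labelling of the legs inherited from $u_{0}$ at $k=0$.

\

{\it Step 4. Lifting $\phi$ to $\cT$.}

The function $|Y\Phi|$ determines a model $\Phi$ up to the six isometries of $\bC$ which permute the sectors. Suppose that $|x-x'|\leq\rho_{k}/2$. Since $\Phi_{x,k}$ and $\Phi_{x',k}$ both fit, they agree on $B(x,\rho_{k})$ up to one of these isometries and an error $\omega\lambda\rho_{k}$, where $\omega\rightarrow0$ as $\gamma\rightarrow0$. (Changes of normal coordinates contribute only a relative error $O(\rho_{*})$.) We claim that the isometry is the identity. This is true for $k=0$. If it is true for $k-1$, then by Step 3 the two models at level $k$ differ by at most $C\theta^{-1}(\omega+\gamma)\lambda\rho_{k}$. For small $\gamma$ this excludes the other five isometries.

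Given $y\notin\Sigma$ within $\rho_{*}/4$ of $\Sigma$, choose a nearest point $x\in\Sigma$ and an integer $k\geq0$ with $\rho_{k+1}/8\leq|y-x|\leq\rho_{k}/4$. By (\ref{signed}), on a ball about $y$ of radius comparable to $\rho_{k}$ the section $\phi$ is close to $\pm\real\Phi_{x,k}^{3/2}$. Let $u$ be the image of $\phi$ on this ball under the map $\iota$ constructed from $Y\Phi_{x,k}$ in place of $u_{0}$. Different choices of $x$ and $k$ give models which are close, with the same labelling, so they give the same $u$. Farther from $\Sigma$, Step 1 lets us define $u=\iota\phi$ using $u_{0}$ itself, and the definitions again agree.

We obtain a section $u$ of $\cT$ over $\Omega\setminus\Sigma$ with $|u|=|\phi|$. Locally it is a solution of the Laplace equation with values in a line, so it is harmonic and has no triple points. Extend it continuously by $u=o$ on $\Sigma$. The functions $\beta_{j}(u)$ are bounded supersolutions off a set of capacity zero, so they are $W^{1,2}_{\rm loc}$ supersolutions on $\Omega$. Hence $u$ is harmonic on $\Omega$, and by Step 1 the pair $(u,\phi)$ is a weak solution. The models $\Phi_{x,k}$ show that each $x\in\Sigma$ is a triple point. This completes the proof of Theorem 1. \done

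\section{The obstruction in the degenerate case}

In this section all data are smooth, $h=h_{0}$ is fixed, and $\bB(p)=0$ at a point $p\in\Sigma_{0}$. We write $\|\ \|_{j}$ for $C^{j}$ norms. For a small section $v$ of $N$, let $\Sigma_{v}$ be the image of $x\mapsto\exp v(x)$.

We quote the following from \cite{D}, with the numbering of the arXiv version of December 2019. The trivialisation constructed there in Section 4 represents the coefficient $\bA$ for $(\Sigma_{v},g)$ by a section $F(g,v)$ of $N^{-1/2}$ over $\Sigma_{0}$.
\begin{description}
\item[(D1)] $F$ is a smooth map between open sets in Fr\'echet spaces of smooth sections (Propositions 8 and 9).
\item[(D2)] Its derivative in $v$ has the form
$$\partial_{v}F(w)={\textstyle\frac32}\bB_{v}J_{v}w+\Lambda_{v}(F,w)$$
(Section 4.1 and Proposition 11). Here $\bB_{v}$ is the second coefficient for $\Sigma_{v}$. The section $J_{v}w$ is the normal velocity of $\Sigma_{v}$, so for $g=g_{0}$ the real-linear bundle map $J_{v}$ is $1+O(\|v\|_{1})$. The map $\Lambda$ is smooth, and is bilinear in the two arguments shown. In particular $\|\Lambda_{v}(F,w)\|_{0}\leq C\|F\|_{k}\|w\|_{k}$ for some fixed $k$, when $v$ is small.
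\item[(D3)] The corresponding derivative of $\phi$ is the harmonic section with singular term $-\frac12\real(FJ_{v}w\,\zeta^{-1/2})$. After increasing $k$, it is bounded at $y$ by $C\|F\|_{k}\|w\|_{k}\,\dist(y,\Sigma_{v})^{-1/2}$ (Theorem 4, Corollary 1 and the proof of Proposition 11).
\item[(D4)] There is a harmonic section $H$ of $N_{p}^{-1/2}\otimes E$ over $M\setminus\Sigma_{0}$ such that, for $f$ in the domain of the Laplacian considered in \cite{D}, the leading coefficient of $f$ at $p$ is $\int_{M}H\,\Delta f$ (Section 5.2). Every value of this coefficient occurs for some $f$.
\end{description}

We also need the fact that $\phi_{0}$ vanishes to finite order: there are $c_{0}>0$ and an integer $K$ such that
\begin{equation}\label{finite}
\sup_{B(x,\rho)}|\phi_{0}|\geq c_{0}\rho^{K/2}
\end{equation}
for all $x\in\Sigma_{0}$ and small $\rho$. This follows from the doubling inequality given by monotonicity of the frequency function \cite{GL}. The integrations by parts in that argument remain valid across $\Sigma_{0}$, since $\phi_{0}=O(r^{3/2})$ and $\nabla\phi_{0}=O(r^{1/2})$. The constants are uniform in $x$ by compactness, because $\phi_{0}$ vanishes on no open set.

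\subsection{The family of metrics}

\begin{lem}
The variations $\dot g$ of the metric with compact support in $M\setminus\Sigma_{0}$ produce all possible first variations of $\bA(p)$.
\end{lem}

{\bf Proof.} Otherwise some nonzero real linear functional on $N_{p}^{-1/2}$ annihilates all these first variations. Let $H'$ be its composite with $H$. By (D4) and integration by parts, the tensor
$${\textstyle\frac12}\big(d\phi_{0}\otimes dH'+dH'\otimes d\phi_{0}-\langle d\phi_{0},dH'\rangle g_{0}\big)$$
is $L^{2}$-orthogonal to every such $\dot g$, so it vanishes. (Here $\phi_{0}$ is regarded as a section of $E_{+}$.) Evaluating it on the two gradients gives $|d\phi_{0}|^{2}|dH'|^{2}=0$. By unique continuation $d\phi_{0}\neq0$ on a dense set. So $H'$ is parallel, and hence zero because of the holonomy of $E$. This contradicts the last sentence of (D4). \done

For $c=c_{1}+ic_{2}$ put $g_{c}=g_{0}+c_{1}\dot g_{1}+c_{2}\dot g_{2}$, and write $F(c,v)$ for $F(g_{c},v)$. Let $\Gamma=\partial_{c}F(0,0)$. By Lemma 6 we can choose $\dot g_{1},\dot g_{2}$ so that $c\mapsto(\Gamma c)(p)$ is a real-linear isomorphism.

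Suppose, contrary to Theorem 2, that there is a continuous family $v(c)$ with $v(0)=0$ and $F(c,v(c))=0$. For small $\sigma>0$, let $W$ be the convex hull of the sections $\lambda v(c)$ with $\lambda\in\bC$, $|\lambda|\leq1$ and $|c|\leq\sigma$. Put
$$\nu=\max_{|c|\leq\sigma}\|v(c)\|_{0},\qquad S=\sup_{w\in W}\|F(0,w)\|_{0}.$$
Since $\Gamma\neq0$ we have $\nu>0$. As $\sigma\rightarrow0$ the set $W$ shrinks to $0$ in $C^{\infty}$. All asymptotic notation below refers to this limit, and is uniform over $W$ and over $\Sigma_{0}$. By (D1),
\begin{equation}\label{first}
F(0,v(c))=-\Gamma c+o(\sigma)\qquad\mbox{for }|c|\leq\sigma.
\end{equation}
For $w\in W$, any fixed norm of $w$ or $F(0,w)$ is bounded when $\sigma$ is small. So interpolation gives, for each fixed $j$ and $\tau>0$,
\begin{equation}\label{interp}
\|w\|_{j}\leq C\nu^{1-\tau},\qquad\|F(0,w)\|_{j}\leq CS^{1-\tau}.
\end{equation}

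\subsection{Approximate holomorphy}

\begin{lem}
For small $\sigma$ we have $\nu^{K}\leq CS$.
\end{lem}

{\bf Proof.} Choose $w\in W$ and $x_{0}\in\Sigma_{0}$ with $|w(x_{0})|=\nu$. Since $\|w\|_{1}$ is small, every $y\in B(x_{0},\nu/4)$ has the form $\exp(\lambda w(x))$ with $|\lambda|\leq1$ and $|w(x)|\geq\nu/2$. We may suppose that $\lambda\neq0$.

For $0\leq\tau\leq1$ let $\phi_{\tau}$ be the harmonic section for $g_{0}$ and $\Sigma_{\tau\lambda w}$. The distance from $y$ to this submanifold is at least a fixed multiple of $(1-\tau)|\lambda|\nu$, and $\phi_{\tau}(y)\rightarrow0$ as $\tau\rightarrow1$. By (D3) and (\ref{interp}),
$$|\phi_{0}(y)|\leq C\int_{0}^{1}S^{1/2}\,|\lambda|\nu^{1/2}\,\big((1-\tau)|\lambda|\nu\big)^{-1/2}d\tau\leq CS^{1/2}.$$
The lemma now follows from (\ref{finite}). \done

Lemma 7 and (\ref{interp}) give $\|F(0,w)\|_{k}\leq CS^{1-1/(4K)}\leq CS\nu^{-1/4}$ and $\|w\|_{k}\leq C\nu^{3/4}$. So the nonlocal term in (D2) is negligible:
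\begin{equation}\label{small}
\|\Lambda_{w}(F(0,w),w')\|_{0}\leq CS\nu^{1/2}=o(S)\qquad\mbox{for }w,w'\in W.
\end{equation}

For each $x\in\Sigma_{0}$ choose $c_{x}$, with $|c_{x}|\leq\sigma$, which maximises $|v(c)(x)|$. Put $w_{x}=v(c_{x})$. For $w\in W$ we can write $w(x)=\lambda_{x}(w)\,w_{x}(x)$, where $\lambda_{x}(w)\in\bC$ has modulus at most $1$. If $w_{x}(x)=0$ we set $\lambda_{x}(w)=0$.

\begin{prop}
For each $x\in\Sigma_{0}$ there is a holomorphic polynomial $P_{x}$ of degree at most $K$, with values in $N_{x}^{-1/2}$, such that
$$F(0,w)(x)=P_{x}(\lambda_{x}(w))+o(S)\qquad\mbox{for all }w\in W.$$
We have $P_{x}(0)=0$ for every $x$, and $P_{p}'(0)=0$.
\end{prop}

{\bf Proof.} Suppose that $w,w'\in W$ agree at $x$, and integrate (D2) along the segment between them. The first term vanishes at $x$, so by (\ref{small}) the values $F(0,w)(x)$ and $F(0,w')(x)$ differ by $o(S)$. If $w_{x}(x)=0$ we can therefore take $P_{x}=0$. In general it suffices to approximate the function
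$$G(\lambda)=F(0,\lambda w_{x})(x),\qquad|\lambda|\leq1.$$

Let $G_{K}$ be its Taylor polynomial at $0$, of degree $K$ in $\lambda$ and $\bar\lambda$. By (D1) and (\ref{interp}), the derivatives of $G$ of order $K+1$ are $O(\|w_{x}\|_{j}^{K+1})=O(\nu^{K+1/2})$, for some fixed $j$. By Lemma 7 it follows that $G-G_{K}=o(S)$ in $C^{1}$ on the unit disc. Now $|G|\leq S$, and all norms on the polynomials of degree at most $K$ are equivalent. So $\|G\|_{C^{1}}\leq CS$.

Multiplication by $\bB_{v}$ is complex linear and $J_{v}=1+o(1)$. So (D2) and (\ref{small}) give
$$\Big|\frac{\partial G}{\partial\bar\lambda}\Big|\leq o(1)\Big|\frac{\partial G}{\partial\lambda}\Big|+o(S)=o(S).$$
Thus every coefficient of $G_{K}$ which involves $\bar\lambda$ is $o(S)$, and we let $P_{x}$ be the sum of the remaining terms. Finally $F(0,0)=0$, so $P_{x}(0)=0$ and, by (D2), $P_{x}'(0)=\frac32\bB(x)w_{x}(x)$. This vanishes at $x=p$. \done

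\subsection{Proof of Theorem 2}

By (\ref{first}) and Proposition 5,
\begin{equation}\label{root}
P_{x}\big(\lambda_{x}(v(c))\big)=-(\Gamma c)(x)+o(\sigma+S)\qquad\mbox{for }|c|\leq\sigma.
\end{equation}
If $w_{x}(x)\neq0$, the continuous function $c\mapsto\lambda_{x}(v(c))$ takes the values $0$ and $1$. So for each $j=0,\dots,K$ it takes some value of modulus $j/K$. Lagrange interpolation at these $K+1$ points gives
$$\sup_{|\lambda|\leq1}|P_{x}(\lambda)|\leq C\sigma+o(S).$$
The same bound is trivial if $w_{x}(x)=0$. Proposition 5 then gives $S\leq C\sigma+o(S)$, and so $S\leq C\sigma$.

Now take $x=p$. The polynomials $\sigma^{-1}P_{p}$ are bounded. Along a sequence $\sigma\rightarrow0$ they converge to a holomorphic polynomial $P$ with $P(0)=P'(0)=0$. The maps $\lambda^{\sigma}(c)=\lambda_{p}(v(\sigma c))$ are continuous maps of the closed unit disc to itself which fix $0$. By (\ref{root}),
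$$P(\lambda^{\sigma}(c))\rightarrow-(\Gamma c)(p)\quad\mbox{uniformly for }|c|\leq1.$$
In particular $P$ is not identically zero, so it has a zero of some finite order $m\geq2$ at the origin.

Choose a closed disc $D$ about $0$ which contains no other zero of $P$. Then choose $c_{*}\in(0,1)$ so that $|(\Gamma c)(p)|<\frac12\min_{\partial D}|P|$ for $|c|\leq c_{*}$. For small $\sigma$ the image of $\{|c|\leq c_{*}\}$ under $\lambda^{\sigma}$ misses $\partial D$. It is connected and contains $0$, so it lies in $D$.

Consider the loop $P\circ\lambda^{\sigma}$ on the circle $|c|=c_{*}$. It is close to $-(\Gamma c)(p)$, so its winding number about zero is $\pm1$. But $\lambda^{\sigma}$ maps this circle into $D\setminus\{0\}$, so the winding number is a multiple of $m$. This contradiction proves Theorem 2. \done

In Corollary 1, the first statement implies the third by Theorem 1. The third implies the second, since $\Sigma_{0}\in\cV_{\delta}$ and Theorem 1 applies for every $s$. The second implies the first by Theorem 2.

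\end{document}
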